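\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\tame}{\lessapprox}
\newcommand{\sN}{\mathsf N}
\newcommand{\sm}{\mathsf m}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dv}{div}

\title[Almost every IPM solution blows up]{Almost Every Solution of the Unforced IPM Equation Blows Up in Finite Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that finite-time blow-up is typical for the incompressible porous media equation on $\R^2$, with no force, boundary, or symmetry. For every $s>2$, the data in $H^s(\R^2)$ that generate a global solution form a Haar null set. The same holds in a family of Hilbert spaces of $C^\infty$ functions. We also construct a smooth, compactly supported density whose blow-up survives every perturbation that is small in a Hilbert norm one derivative stronger than its own.
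\end{abstract}

\maketitle

\section{Introduction}

It is now known that several of the basic inviscid models of incompressible flow can form singularities from smooth data in the absence of boundaries. The data in these theorems are assembled from infinitely many oscillations, each adjusted to the flow created by the previous ones. It is natural to ask whether singularities are an accident of such preparation, or whether a typical solution also has one. For the Euler equations this question is raised, for instance, by F\"oldes and Sy \cite{FS}.

We study it for the incompressible porous media (IPM) equation
\begin{equation}\label{ipm}
\partial_t\rho+u\cdot\nabla\rho=0,\qquad u=-\nabla p-\rho e_2,\qquad \dv u=0\quad\text{on }\R^2 .
\end{equation}
C\'ordoba and Mart\'inez-Zoroa \cite{CMZ} proved blow-up for this equation with a spatially smooth source. Alp\"oge, Buckmaster, and Coiculescu \cite{ABC} obtained, on the torus, a source that is smooth in space and time. Zheng \cite{Zh} and Dai \cite{Dai} then removed the source. Each of their theorems provides an odd smooth datum on $\mathbb T^2$ that blows up.

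Our aim is to pass from one datum to almost all data. We show that almost every density in $H^s(\R^2)$ blows up, for every $s>2$, and that the same is true in certain Hilbert spaces of smooth functions. ``Almost every'' has its standard translation-invariant meaning, due to Christensen \cite{Chr} and to Hunt, Sauer, and Yorke \cite{HSY}. To our knowledge, this is the first theorem of this kind for an incompressible fluid equation.

Much of the framework is inherited. The cascade of oscillatory layers with transported phases is due to C\'ordoba and Mart\'inez-Zoroa. Fourier truncation is used to prevent a loss of derivatives, as in \cite{ABC}. As in the Euler construction \cite{OAI} and in \cite{Zh,Dai}, all layers are seeded at time zero, and mean and oscillatory errors are corrected alternately. The formula for the growth of a layer's gradient used in Section~\ref{ss:last} appears in \cite{Zh,Dai}. An amplifying layer is held horizontal, by means of a force, in the Boussinesq construction \cite{AB}. A strain accumulated from many weak scales recalls Elgindi's mechanism \cite{Elg}.

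Three ingredients are new. The first is a cascade in which each layer grows at essentially the largest rate the energy estimate allows, so that no error can outrun it. The second is a tree of seeds containing, for every admissible perturbation, one branch that carries out this cascade. The third is a local regularity theorem that confines the damage done by the other branches.

This paper was written by a language model. Its proofs have not been checked by a proof assistant.

\section{Overview}

The velocity in \eqref{ipm} is the Fourier multiplier $u=u(\rho)$ with symbol
\[
\sm(\xi)=-\frac{\xi_1\xi^\perp}{|\xi|^2},\qquad \xi^\perp=(-\xi_2,\xi_1).
\]
Note that $|\sm|\le1$ and $\sm(\xi)\cdot\xi=0$. For $s>2$, each $\rho_0\in H^s(\R^2)$ generates a unique maximal solution $\rho\in C([0,T_*);H^s)$. If $T_*=T_*(\rho_0)$ is finite, then $\int_0^{T_*}\|\nabla\rho\|_{L^\infty}dt=\infty$; see \cite{CGO}. In particular, $T_*$ does not depend on $s$.

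For $s>2$ and $b\ge1$, let $H^{s,b}$ be the Hilbert space of real functions with norm
\[
\|f\|_{s,b}^2=\int_{\R^2}e^{2\psi(\log\langle\xi\rangle)}|\widehat f(\xi)|^2\,d\xi,\qquad \psi(y)=sy^b .
\]
Thus $H^{s,1}=H^s$. For $b>1$, the space $H^{s,b}$ is contained in every Sobolev space.

A Borel subset $\mathcal G$ of a separable Banach space is \emph{Haar null} if some compactly supported Borel probability measure gives mass zero to every translate of $\mathcal G$. Its complement is then called \emph{prevalent}. In finite dimensions the Haar null sets are the Lebesgue null sets. In general they have empty interior, and countable unions of them are Haar null \cite{Chr,HSY}.

\begin{theorem}[Almost every solution blows up]\label{thm:main}
There is $b_0>1$ such that, for every $s>2$ and $1\le b\le b_0$, the set
\[
\{\rho_0\in H^{s,b}:\ T_*(\rho_0)=\infty\}
\]
is Haar null. More precisely, there is a random function $\Xi$, with values in a compact subset of the unit ball of $H^{s,b}$, such that for every $\rho_0\in H^{s,b}$,
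\[
T_*(\rho_0+\Xi)<\infty\quad\text{almost surely}.
\]
\end{theorem}

\begin{theorem}[Stability under smoother perturbations]\label{thm:stable}
For $s$ and $b$ as above, there are a compactly supported $\Theta\in H^{s,b}$ and $\eta>0$ such that $T_*(\Theta+h)\le1$ whenever $\|h\|_{s,b}+\|\nabla h\|_{s,b}\le\eta$.
\end{theorem}

For $b>1$ we have $\Theta\in C_c^\infty(\R^2)$, and $h$ may be any function that is small in a fixed analytic or Gevrey norm. No symmetry or orthogonality condition is imposed on $h$.

We do not prove that the blow-up data contain an open subset of $H^{s,b}$. That would imply blow-up from analytic data, which our method does not reach. We also give no description of the solution at its singular time.

\subsection{Strategy}\leavevmode

\paragraph{\textbf{A cascade that saturates the energy estimate.}}
A perturbation of a background $\bar\rho$ grows in $L^2$ at rate at most $\|\nabla\bar\rho\|_{L^\infty}$. In the cascades cited above, the new layer grows much more slowly than this. Errors may therefore overtake it, and they are absorbed in a source or cancelled by adjusting the datum.

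The maximal rate is attained when the gradient points upward and the wave vector is horizontal. To reproduce this configuration at each stage, we use many weak layers to create a horizontal strain. The strain turns one last layer horizontal and holds it there. This layer amplifies the next generation by $e^{L}$, and all losses with respect to the energy bound amount to $\exp(L^{1-\varepsilon})$.

\paragraph{\textbf{The tree.}}
The direction and amplitude needed for a seed depend very sensitively on the coarser flow, and hence on the perturbation. We therefore provide all of them. In the core of each seed we place a row of finer seeds, whose parameters run through a fine net. The resulting tree is sparse enough to cost almost nothing in norm. Given the true solution, we select a branch one level at a time. The idea is reminiscent of blenders \cite{BD}.

\paragraph{\textbf{The other branches.}}
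The unselected seeds are amplified too, and we make no attempt to describe them. We use only that $\rho$ is transported. We show that an uncontrolled region spreads at a speed bounded by the oscillation of the density in it, whatever the size of its derivatives. Its effect on the selected branch is then smooth. We account for this effect by taking as background a Fourier truncation of the \emph{true} solution.

\paragraph{\textbf{One spare derivative.}}
A function in $H^s(\R^2)$ may have only $s-1$ derivatives at exceptional points, and a prevalent one does have such points \cite{FJ}. At almost every point, however, it has $s$ derivatives in the $L^2$ sense. After a random translation, the tree therefore dominates any given function of the same space at all small scales.

\medskip
Section~\ref{sec:packets} constructs packets, and Section~\ref{sec:affine} designs the cascade at the level of ordinary differential equations. Section~\ref{sec:layer} defines the tree and performs one selection. Section~\ref{sec:global} proves the theorems. The local regularity theorem is in the appendix.

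\subsection{Relevant literature}\leavevmode

\paragraph{Singularities for IPM.}
Besides \cite{CMZ,ABC,Zh,Dai}, blow-up is known for infinite-energy solutions \cite{CGO}, with stability inside such a class \cite{CPT}, and for Lipschitz data in a wedge \cite{Dem}. Kiselev and Yao \cite{KY} proved unbounded growth of derivatives for certain smooth data. Stable and unstable self-similar profiles at a boundary have been found numerically \cite{Wang}.

\paragraph{Stability and genericity for Euler.}
Smooth unforced blow-up without boundary is proved in \cite{OAI,ABC2}. Stability within symmetry classes is known for $C^{1,\alpha}$ solutions \cite{EGM} and, with computer assistance, for smooth solutions at a boundary \cite{CH}. In two dimensions, where solutions are global, Alazard and Said \cite{AS} proved that unbounded growth is generic in the sense of Baire.

\section{Cutoffs and oscillatory packets}\label{sec:packets}

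\subsection{Parameters}
Put $\delta=1/100$. We fix, in this order, absolute constants $\varepsilon\le10^{-3}$, $\nu\ll\varepsilon$, and $M\gg1$, and we set $b_0=1+\nu/4$. The integer $n$ is large in terms of these constants and $s$. For \emph{generation} $q\ge0$ set
\[
L=L_q=(n+q)^{4/\varepsilon},\quad \Lambda_q=\sum_{i=0}^qL_i,\quad X=L^{1-\varepsilon},\quad Y=L^{1-5\varepsilon/4},\quad K=\lceil L^{5\nu}\rceil ,
\]
and let $\Lambda_{-1}=0$. Each generation has a scale ratio $R$, defined in Section~\ref{ss:tree}, with
\begin{equation}\label{R}
L^{1-4\nu}\le\log R\le L/10 .
\end{equation}

The constants $C,c$ and those in $\lesssim$ are independent of $n$ and $q$. In Lemma~\ref{lem:stab} and in the appendix they are absolute. We write $f\tame g$ if $f\le\exp(L^{1-\varepsilon+C\nu})g$ with an absolute $C$. This absorbs every factor $\exp(K^CX)$, and in particular the combinatorial constants produced by $K^C$ derivatives. Only finitely many such $C$ occur, and $\nu$ is chosen so that $C\nu<\varepsilon/2$. These factors are therefore $R^{o(1)}$.

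A quantity is \emph{negligible} if it is $O(\exp(-R^c))$. The lengths, amplitudes, and global bounds used in generation $q$ lie between $\exp(-L^C)$ and $\exp(L^C)$, so negligibility does not depend on the units. Working \emph{in units of $r$} means dividing lengths, densities, and velocities by $r$. This preserves \eqref{ipm}, time, and first derivatives.

\subsection{Kernels}
Fix a radial function $0\le\chi\le1$ of Gevrey class $2$, equal to $1$ on $B(0,1)$ and supported in $B(0,2)$. Let $P_d$ be the multiplier $\chi(d\xi)$, and put
\[
T_d=u\circ(1-P_{2d}).
\]
Then $\|T_d\|_{L^2\to L^2}\le1$, and $T_d=u$ on the range of $1-P_d$.

The kernel of $P_d$ has vanishing moments of all positive orders. By the Gevrey bounds, the kernel of $\nabla^mP_d$ is at most $C^{m+1}d^{-2-m}e^{-c\sqrt{|x|/d}}$. Summing dyadic pieces, the kernel of $T_d$ is $O(|x|^{-2}e^{-c\sqrt{|x|/d}})$ off the origin. Schur's test gives
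\begin{equation}\label{comm}
\|[\zeta,T_d]\|_{L^2\to L^2}\lesssim d\|\nabla\zeta\|_{L^\infty}.
\end{equation}
By the same bounds, these estimates and Bernstein's inequalities hold \emph{locally}. Values at distance $r\ge d$ from the set under consideration enter only with a factor $e^{-c\sqrt{r/d}}$.

\subsection{Approximate solutions}
Let $\beta,\Gamma:[0,1]\to[0,e^X]$ with $\int_0^1\beta\le X$, and put
\[
W(t)=\exp\Big(-\int_t^1\Gamma\Big).
\]
A \emph{background of order $m_0$} is a pair of bounded vector fields $v,g$ on $[0,1]\times\R^2$ with
\[
\dv v=0,\quad |\nabla v|\le\beta,\quad |g|\le\Gamma+1,\quad |\nabla^{m+1}v|+|\nabla^mg|\le1\quad(1\le m\le m_0).
\]
For $T=T_d$ with $d\ge1$, define
\[
\mathcal E(\theta)=\partial_t\theta+(v+T\theta)\cdot\nabla\theta+g\cdot T\theta .
\]
Let $m\le m_0\le2K^3$. If $\partial_t\theta+v\cdot\nabla\theta+g\cdot T\theta=f$, then
\[
\tfrac d{dt}\|\nabla^m\theta\|_{L^2}\le(\Gamma+1+Cm\beta)\|\nabla^m\theta\|_{L^2}+C^m\|\theta\|_{H^{m-1}}+\|f\|_{H^m},
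\]
where the middle term is absent for $m=0$. The coefficient of $\Gamma$ is exactly one, so induction on $m$ gives
\begin{equation}\label{lin}
\sup_t\frac{\|\theta(t)\|_{H^m}}{W(t)}\tame\frac{\|\theta(0)\|_{H^m}}{W(0)}+\sup_t\frac{\|f(t)\|_{H^m}}{W(t)} .
\end{equation}

\begin{lemma}[Slow correction]\label{lem:slow}
Let $(v,g)$ have order $m=2K^3$, and let $\|f\|_{H^m}\tame R^{-M}W$. Then $\mathcal E(\theta)=f$, $\theta(0)=0$ has a solution on $[0,1]$ with $\|\theta\|_{H^m}\tame R^{-M}W$.
\end{lemma}

\begin{proof}
Since $T\theta$ is divergence free, the quadratic term adds at most $C^{m^2}\|\theta\|_{H^m}^2$ to the differential inequalities above. Local existence by the energy method and a continuity argument finish the proof.
\end{proof}

\begin{proposition}[One packet]\label{prop:packet}
Let $(v,g)$ have order $K^3$, let $|\omega|=1$, and let $|\alpha|\tame W(0)$. Define $\sigma$ and $\gamma$ by
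\[
(\partial_t+v\cdot\nabla)\sigma=0,\quad (\partial_t+v\cdot\nabla)\gamma=-g\cdot\sm(\nabla\sigma)\gamma,\quad \sigma(0)=\omega\cdot x,\quad\gamma(0)=\alpha\chi .
\]
There is a function $\theta$ with $\theta(0)=\alpha R^{-1}\chi(x)\sin(R\omega\cdot x)$ such that
\[
\|\mathcal E(\theta)\|_{H^4}\tame R^{-K}W,\qquad \|\theta\|_{H^{2K}}\tame R^{2K}W,
\]
and, for $0\le m\le4$,
\begin{equation}\label{lead}
\big|\nabla^m(\theta-R^{-1}\gamma\sin R\sigma)\big|+\big|\nabla^m(T\theta-R^{-1}\gamma\,\sm(\nabla\sigma)\sin R\sigma)\big|\tame R^{m-2}.
\end{equation}
\end{proposition}

\begin{proof}
We have $e^{-X}\le|\nabla\sigma|\le e^X$, and the higher derivatives of $\sigma$ are $\tame1$. Hence \eqref{lin} also holds when $g\cdot T$ is replaced by multiplication by $g\cdot\sm(\nabla\sigma)$.

For an integer $l\ne0$,
\[
e^{-ilR\sigma}\Delta(\phi e^{ilR\sigma})=-l^2R^2|\nabla\sigma|^2\phi+ilR(2\nabla\sigma\cdot\nabla\phi+\phi\Delta\sigma)+\Delta\phi .
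\]
Given $a$, solve $\Delta(\phi e^{ilR\sigma})=ae^{ilR\sigma}$ in powers of $R^{-1}$, keeping $K+20$ terms, and use $u\circ\Delta=-\nabla^\perp\partial_1$. The function $P_{2d}(ae^{ilR\sigma})$ is small by $K+20$ integrations by parts. We obtain
\begin{equation}\label{symb}
T(ae^{ilR\sigma})=e^{ilR\sigma}\big(\sm(\nabla\sigma)a+R^{-1}D_la\big)+r,\qquad\|r\|_{H^8}\tame R^{-K-10}\|a\|_{H^{3K}},
\end{equation}
where $D_l$ is a differential operator of order at most $3K$ whose coefficients, with their derivatives, are $\tame1$. We drop the remainders $r$; their total contribution is admissible in all the assertions.

Say that a real sum $\sum_{|l|\le C^K}\theta_le^{ilR\sigma}$ has \emph{order $p$} if $\|\theta_l\|_{H^m}\tame R^{-p}W$ for the available values of $m$. If $\theta$ and $\theta'$ have orders $p$ and $p'$, then $T\theta\cdot\nabla\theta'$ has order $p+p'$, because $\sm(\nabla\sigma)\cdot\nabla\sigma=0$. The only exception is the term in which $T\theta_0$ differentiates a phase of $\theta'$. That term has order $p+p'-1$ and no zero harmonic.

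Start from $R^{-1}\gamma\sin R\sigma$, which has order $1$ and a residual of order $2$. Suppose that the residual has order $p\ge2$. First cancel its zero harmonic, by solving the linear equation for $\partial_t+v\cdot\nabla+g\cdot T$ with zero initial data. By \eqref{lin} the correction has order $p$. The only new term of order $p$ is its interaction with the leading wave, which has no zero harmonic. Next cancel the nonzero harmonics, by solving the linear equation for $\partial_t+v\cdot\nabla+g\cdot\sm(\nabla\sigma)$ with zero data. The zero harmonic of $\theta$ has order at least $2$, so the residual now has order $p+1$.

Stop at $p=K+5$. Each step loses $O(K)$ derivatives, so $K^3$ derivatives suffice. The product of $O(K)$ factors of the type allowed by $\tame$ is again of that type.
\end{proof}

\section{Affine geometry and sharp amplification}\label{sec:affine}

\subsection{Fields and waves}
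A \emph{field} is a pair $F=(B,G)$, where $B(t)$ is a continuous trace-free matrix and $G'=BG$. It represents the velocity $-B^{\mathsf T}x$ and the density $G\cdot x$. Write $\xi\wedge\zeta=\xi_1\zeta_2-\xi_2\zeta_1$, and set
\[
\kappa(\xi)=-G\cdot\sm(\xi)=\frac{\xi_1(\xi\wedge G)}{|\xi|^2},\qquad
\sN(a)=-a\,\sm(a)^{\mathsf T}=\frac{a_1}{|a|^2}\begin{pmatrix}-a_1a_2&a_1^2\\-a_2^2&a_1a_2\end{pmatrix}.
\]
A \emph{covector} is a solution of $\xi'=B\xi$, and its \emph{slope} is $|\xi_2/\xi_1|$. A \emph{wave} over $F$ is zero or a solution of
\[
a'=Ba+\kappa(a)a .
\]
This is the equation satisfied by the gradient $\gamma\nabla\sigma$ of a packet along a trajectory. A wave is a time-dependent multiple of a covector.

Since $\sN(a)\zeta=a_1|a|^{-2}(a\wedge\zeta)a$, the pair $F+a:=(B+\sN(a),G+a)$ is again a field. If $a\wedge G\neq0$ and $\zeta$ is a covector of $F$, then
\begin{equation}\label{shear}
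\zeta+\frac{a\wedge\zeta}{a\wedge G}\,a\quad\text{is a covector of }F+a .
\end{equation}
Indeed, the quotient is constant in time.

For $q\ge1$ put $k=L^{-\varepsilon}$, $\tau_0=(\log L)^2$, and
\[
f(\varphi)=\int_0^\varphi\frac{e^y\,dy}{1+k^2e^{4y}},\qquad S=f(\infty)\simeq k^{-1/2}.
\]
Define $A_0=L_0$, $S_0=0$, and
\[
S_q=SA_{q-1},\qquad A_q=L_qS_q,\qquad E_q(t)=A_qe^{-S_q(1-t)} .
\]
Let $J_0=[0,1]$ and $t_0=0$. For $q\ge1$ let $J_q=[t_q,1]$, where $E_q(t_q)=L^{-\delta}A_q$, and let $I_q=[1-\tau_0/A_{q-1},1]$. Then $J_{q-1}\supset I_q\supset J_q$. With $I_0=\emptyset$, define for $q\ge-1$
\[
\Gamma_q=1+\sum_{i=0}^q\Big((1+L_i^{-\delta})E_i+4L_i^{-\delta}A_i1_{I_i}+L_{i+1}^{1/3}A_i1_{I_{i+1}}\Big).
\]
This function is nondecreasing in time, and
\begin{equation}\label{Gam}
\Gamma_q\le e^Y,\qquad \Big|\int_0^1\Gamma_q-\Lambda_q\Big|\le Y .
\end{equation}

Generation $q$ consists of $N_q$ consecutive \emph{levels}, and levels are numbered $j=1,2,\dots$. We take $N_0=\lceil L_0^2\rceil$. For $q\ge1$, Lemma~\ref{lem:stack} fixes $N_q\le L^{2\nu}$ as a function of $L$. If $j$ belongs to generation $q$, put $\Gamma^j=\Gamma_q$ when $j$ is its last level, and $\Gamma^j=\Gamma_{q-1}$ otherwise. Also put $\Gamma^0=1$.

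The errors of the partial differential equation are conveniently described by a game. Start from $F_0=0$. At level $j$ we choose a wave $a_j$ over $F_{j-1}$. An opponent then chooses any field $F_j=(B_j,G_j)$ with
\begin{equation}\label{game}
\sup_{[0,1]}|F_j-(F_{j-1}+a_j)|\le e^{-X}.
\end{equation}

\begin{proposition}[Sharp cascade]\label{prop:game}
There is a strategy such that, at each level $j$ of each generation $q$,
\begin{equation}\label{gamebounds}
\max\{|G_{j-1}|+|a_j|,\,|G_j|,\,|B_j|\}\le\Gamma^j,\qquad\int_0^1|B_j|\le Y,\qquad|a_j(0)|\le e^{X-\Lambda_{q-1}} .
\end{equation}
At the last level of generation $q$, $|G_j(1)|\ge A_q-1$. In generation $0$ all waves vanish except the last, which has $a_j(0)=L_0e_2$.
\end{proposition}

We prove the first bound in a stronger form: the sum of the lengths of all waves and all errors up to level $j$ is at most $\Gamma^j$.

\begin{definition}
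A field is a \emph{$q$-amplifier} if the following hold.
\begin{enumerate}[label=(A\arabic*)]
\item $|B-S_q\diag(-1,1)|+|G_1|\le L^{-1-2\delta}A_q$ on $J_q$, and $|G_2(1)-A_q|\le1$.
\item $|B_{12}|+|B_{21}|+|G_1|\le L^{-6/5}A_q$ on $I_{q+1}$.
\item $|G|\le\Gamma_q$ and $\int_0^1|B|\le Y$. Every covector of slope at most $1$ at $t_q$ satisfies $\int_0^{t_q}(\Gamma_q-\kappa)\le Y$.
\end{enumerate}
\end{definition}

Here and in the rest of this section, the subscripts $1,2$ denote components. After generation $0$ the field is $(0,L_0e_2)+O(e^{-X/2})$, which is a $0$-amplifier. Fix $q\ge1$, and assume that generation $q$ starts from a $(q-1)$-amplifier $F$. Let $t^*$ be the left endpoint of $I_q$.

\subsection{The history of a wave}

\begin{lemma}\label{lem:history}
Let $\widetilde F$ be a field within $e^{-X/2}$ of $F$ on $[0,t_{q-1})$, and within $L^{-10}E_{q-1}$ of $F$ on $[t_{q-1},t^*]$. Let $a$ be a wave over $\widetilde F$ of slope at most $3k$ at $t^*$. Then
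\[
\int_0^{t^*}(\Gamma_{q-1}-\kappa(a))\le Y_{q-1}+CL^{1-2\varepsilon}.
\]
Moreover, $|a(t)|/|a(t^*)|$ is at most $2E_{q-1}(t)/A_{q-1}$ on $[t_{q-1},t^*]$, and at most $e^{-L/3}$ on $[0,t_{q-1}]$.
\end{lemma}

\begin{proof}
The ratio $z=a_2/a_1$ solves $z'=\widetilde B_{21}+(\widetilde B_{22}-\widetilde B_{11})z-\widetilde B_{12}z^2$. The main term $2S_{q-1}z$ does not increase $|z|$ backward in time. By (A1), the errors have integral $O(L^{-2\delta}\log L)\ll k$. Thus $|z|\le4k$ on $[t_{q-1},t^*]$.

By (A1) and $G'=BG$, we have $G_2=(1+O(L^{-\delta}))E_{q-1}$ there. Hence $\kappa\ge(1-Ck^2)E_{q-1}$. Since $\int_{J_{q-1}}(\Gamma_{q-1}-E_{q-1})\le L^{1-\delta/2}$, this interval contributes $O(k^2L)$ to the integral. On it we also have $(\log|a|)'\ge\frac23E_{q-1}\ge S_{q-1}$. This gives the first pointwise bound, and $|a(t_{q-1})|\le e^{-L/2}|a(t^*)|$.

On $[0,t_{q-1}]$, the direction of $a$ is within $e^{CY-X/2}$ of that of a covector of $F$ to which (A3) applies. This proves the integral bound. Since $\kappa\le\Gamma_{q-1}+1$, it also gives $|a(t)|\le e^{CY}|a(t_{q-1})|$.
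\end{proof}

\subsection{A persistent horizontal strain}
In this subsection and the next we ignore the opponent and work on $I_q$. We use the time $\tau=A_{q-1}(t-1)\in[-\tau_0,0]$, and we divide fields and waves by $A_{q-1}$.

Let $\xi^\pm$ be the covectors of $F$ with $\xi^\pm=G/2\pm e_1/(2kG_2)$ at $\tau=0$. Then
\[
G=\xi^++\xi^-,\qquad\xi^+\wedge\xi^-=\frac1{2k}.
\]
The waves parallel to $\xi^\pm$ are the constant multiples of $\alpha^\pm\xi^\pm$, where
\[
\alpha^\pm(\tau)=\exp\Big(\pm\frac1{2k}\int_{-\tau_0}^\tau\frac{\xi_1^\pm}{|\xi^\pm|^2}\Big).
\]
By \eqref{shear}, adding the wave $c\,\alpha^\pm\xi^\pm$ fixes $\xi^\pm$ and adds that wave to $\xi^\mp$. The two identities above persist. So this operation is the exact time-$c$ flow of a vector field $V_\pm$ on the space of curves $(\xi^+,\xi^-,B)$. The flow of $V_++V_-$, with parameter $p$, is
\begin{equation}\label{flow}
\partial_p\xi^\pm=\alpha^\mp\xi^\mp,\qquad\partial_pB=\alpha^+\sN(\xi^+)+\alpha^-\sN(\xi^-).
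\end{equation}
The first equation is invariant under the \emph{mirror symmetry}, which exchanges $\xi^+$ and $\xi^-$ and reverses their first components.

Let $\varphi(\tau,p)$ solve $\varphi_\tau=f(\varphi)$ with $\varphi(-\tau_0,p)=p$. Since $\varphi_p=\exp\int f'(\varphi)\,d\tau$, direct substitution shows that
\begin{equation}\label{model}
\bar\xi^\pm=\tfrac12\big(\pm k^{-1}e^{-\varphi},e^\varphi\big),\qquad\bar\alpha^\pm=\varphi_p,\qquad\bar B=f(\varphi)\diag(-1,1)
\end{equation}
solves \eqref{flow}. Its gradient $e^\varphi e_2$ grows without bound, while its strain stays below $S$.

Put $r=|\bar\xi^\pm|$, $\varphi_*=\frac12\log(1/k)$, and $\varphi_{\max}=\varphi_*+\frac14\log L$. We stop at the value $p_{\max}$ for which $\varphi(0,p_{\max})=\varphi_{\max}$. Writing $\underline\varphi=\min(\varphi,\varphi_*)$, we have
\begin{equation}\label{elem}
kr\simeq e^{\varphi-2\underline\varphi},\qquad f(\varphi)\simeq\min(\varphi,1)e^{\underline\varphi},\qquad\int_{-\tau_0}^0\frac{d\tau}{kr}\lesssim\tau_0 .
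\end{equation}
Also $f\ge\frac12\min(\varphi,1)$, so $\varphi\le e^{-\tau_0/10}$ for $\tau\le-\tau_0/4$. The \emph{relative size} of a variation of $(\xi^+,\xi^-)$ is its supremum over $\tau$ after division by $r$.

\begin{lemma}[Stability]\label{lem:stab}
Consider two paths $p\mapsto(\xi^+,\xi^-)$, $0\le p\le p_{\max}$, within relative distance $L^{-1/2}$ of \eqref{model}. Suppose that they solve the first equation of \eqref{flow} except for finitely many jumps. If their initial difference and all the jumps have total relative size at most $\eta$, then their relative distance is at most $L^{1/400}\eta$.
\end{lemma}

\begin{proof}
By \eqref{elem}, $\alpha^\pm=(1+O(L^{-1/3}))\varphi_p$ on both paths. Let $e$ be the sum of the lengths of the two differences. Between jumps,
\[
\partial_pe\le(1+CL^{-1/3})\varphi_pe+C\varphi_p\frac rk\int_{-\tau_0}^\tau\frac e{r^2}.
\]
Let $\hat e=e\exp(-(1+CL^{-1/3})\varphi)$. Since $r\le e^\varphi/k$,
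\[
\hat e\le\frac{C\eta}k+C\int_0^p\varphi_p\,\mathcal I[\hat e]\,dp,\qquad
\mathcal I[\hat e]=e^{-2\underline\varphi}\int_{-\tau_0}^\tau e^{4\underline\varphi-\varphi}\,\hat e\,d\tau .
\]
Change variables by $d\tau=d\varphi/f(\varphi)$. By \eqref{elem}, $\mathcal I[1]\lesssim\tau_0$. For any nondecreasing $g\geq0$,
\[
\mathcal I[\varphi g(\varphi)]\lesssim g(\varphi)e^{-2\underline\varphi}\int_0^\varphi(1+y)\min(e^{2y},e^{3\varphi_*-y})\,dy\lesssim\underline\varphi\,g(\varphi).
\]
Take $g=(1+\varphi/\varphi_*)^{C_1\varphi_*}$ and $H=1+C_1\tau_0\varphi g$. Then $\varphi g'\ge\frac12C_1\underline\varphi g$. Hence $H'\ge C\mathcal I[H]$ for a large absolute $C_1$. Comparison in the integral inequality gives $\hat e\le C\eta k^{-1}H(\varphi)$. Finally, $k^{-1}H(\varphi_{\max})\le L^{C\varepsilon\log(1/\varepsilon)}$, which is acceptable for small $\varepsilon$.
\end{proof}

\begin{lemma}[Finitely many waves suffice]\label{lem:stack}
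One can add $N_q-2$ waves to $F$ so that the resulting covectors and field satisfy, with \eqref{model} evaluated at $p_{\max}$,
\begin{equation}\label{stack}
|\xi^\pm-\bar\xi^\pm|\le L^{-0.99}r,\qquad|B-\bar B|\le L^{-0.7},\qquad|B_{12}|\le L^{-1.19}.
\end{equation}
The lengths of these waves have sum at most $L^{0.27}$. At $\tau=-\tau_0$ each has length at most $L^{-50}$ and slope at most $2k$.
\end{lemma}

\begin{proof}
We use product formulas of arbitrary order \cite{Yo}. For each $m$ there are real numbers $c_1,\dots,c_{m'}$ with the following property. If $V_\pm$ are $O(h)$ in $C^{m+1}$ on a unit ball, then the alternating composition of their flows for the times $c_i$ differs from the time-one flow of $V_++V_-$ by $O(h^{m+1})$ on the half ball. This is an identity between Taylor polynomials, so it holds in Banach spaces.

Partition $[0,p_{\max}]$ into $\lceil L^\nu\varphi_{\max}\rceil$ intervals on which $\varphi(0,\cdot)$ has equal increments. From $\varphi_p=f(\varphi)/f(p)$ and $|f''|\le3f'$ we get $|\partial_p\log\varphi_p|\le3\varphi_p$. Also, $\varphi_p$ increases with $\tau$. So $\Delta\varphi_p\lesssim L^{-\nu}$ on an interval of length $\Delta$.

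On the relative ball of radius $\tau_0^{-2}$ about \eqref{model}, rescaled to unit size, the fields $\Delta V_\pm$ are $O(L^{-\nu}\tau_0^2)$ in $C^{m+1}$, by \eqref{elem}. Here variations of $B$ are also divided by $r$. Choose $m=m(\nu)$ so that the error of one step is at most $L^{-11}$, and apply the product formula on each interval. This uses $N_q-2=m'\lceil L^\nu\varphi_{\max}\rceil$ waves. The successive states lie on a path that solves \eqref{flow} except for jumps of total relative size at most $L^{-10}$.

At $p=0$, (A1) puts this path within relative distance $C\tau_0/L$ of \eqref{model}. By (A2), it starts within $C\tau_0L^{-6/5}$ of its own mirror image. Lemma~\ref{lem:stab} and a continuity argument give the first bound in \eqref{stack}. A second application shows that the path stays within $L^{-1.195}$ of its mirror image.

Now integrate the equation for $B$. Since $\int r\,d\varphi\le L^{0.26}$, we get the second bound, and also the bound on the sum of the lengths. The entry $\sN_{12}(\xi)=\xi_1^3/|\xi|^2$ is odd in $\xi_1$. Its gradient is $O(e^{4\underline\varphi-4\varphi})$ on the path, because $|\bar\xi_1^\pm|/r\simeq e^{2\underline\varphi-2\varphi}\ge L^{-1/2}$. Therefore
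\[
|B_{12}|\lesssim L^{-6/5}+\tau_0L^{-1.195}\int re^{4\underline\varphi-4\varphi}\,d\varphi\lesssim\tau_0k^{-1}L^{-1.195}.
\]
The last assertion follows from $p_{\max}\le e^{-\tau_0/10}$.
\end{proof}

\subsection{The last two waves}\label{ss:last}
A wave parallel to $G$ has $\kappa=0$. The vertical direction is now essentially that of $G$, so we use one wave to separate the two.

Add the wave $\alpha\xi^+$ with $\alpha(0)=2$. Since $\xi_1^+>0$, we have $0<\alpha\le2$. The new field $F^\circ$ has covectors $\xi^+$ and $\zeta=\xi^-+\alpha\xi^+$, and $G^\circ=\xi^++\zeta$.

On $J_q$ we have $e^{S\tau}\ge L^{-\delta}$, so $Z:=e^{\varphi-\varphi_*}\ge L^{1/4}e^{S\tau}\ge L^{0.24}$. There,
\[
f(\varphi)=S(1+O(Z^{-3})),\qquad|\sN(\xi^+)|=\xi_1^+\simeq S/Z,\qquad\sN_{12}(\xi^+)\simeq S/Z^5 .
\]
By \eqref{stack}, on $J_q$,
\begin{equation}\label{circ}
|B^\circ-S\diag(-1,1)|+|G_1^\circ|\lesssim S/Z,\qquad|B^\circ_{12}|\lesssim SL^{-1.19}.
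\end{equation}

The last wave $a$ is the wave over $F^\circ$ with $a(0)=(LS-G_2^\circ(0))e_2$. Its tilt $\vartheta=a_1/a_2$ solves
\[
\vartheta'=B^\circ_{12}+(B^\circ_{11}-B^\circ_{22})\vartheta-B^\circ_{21}\vartheta^2,\qquad\vartheta(0)=0 .
\]
Hence $|\vartheta|\lesssim L^{-1.19}(e^{3S|\tau|}-1)$ on $J_q$. It follows that $(\log a_2)'=S(1+O(L^{-0.2}))$, and
\begin{equation}\label{last}
|a|\le(1+L^{-0.1})LSe^{S\tau},\qquad|\sN(a)|=|a_1|\lesssim SL^{-0.16}\min(1,S|\tau|)\quad\text{on }J_q .
\end{equation}
Estimates \eqref{circ} and \eqref{last} give (A1) for $F^\circ+a$, with room to spare. On $I_{q+1}$ we have $S|\tau|\le2\tau_0/L$ and $Z\simeq L^{1/4}$. So (A2) holds with $CL^{-5/4}$ in place of $L^{-6/5}$.

For earlier times use $(\log|a|)'=\omega\cdot B^\circ\omega+\kappa(\omega)$, where $\omega=a/|a|$. This expression is linear in the field. For \eqref{model} it equals $(e^\varphi-f)\omega_1^2+f\omega_2^2\ge0$. Adding a wave $\tilde a$ increases it by $\tilde a_2(\omega\wedge\tilde a)^2/|\tilde a|^2$, which is nonnegative for $\tilde a=\alpha\xi^+$. Thus $(\log|a|)'\ge-CL^{-0.7}$, and
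\begin{equation}\label{early}
|a|\le3L^{1-\delta}S\quad\text{on }I_q\setminus J_q .
\end{equation}

It remains to follow directions back to $-\tau_0$. By \eqref{stack}, $\xi_1^-=-(1+o(1))\xi_1^+$. So $a$ is a positive multiple of the covector $\zeta-c\xi^+$, where $c=1+o(1)$ is a constant. For $\tau\le-\tau_0/4$, both $\varphi$ and $\alpha\simeq f(\varphi)/S$ are smaller than any power of $L$. At those times every combination of $\xi^+$ and $\zeta$ with coefficients of opposite signs has slope at most $\frac32k$, and has $\kappa\ge\frac12$. Consequently the last two waves also have length at most $L^{-50}$ and slope at most $2k$ at $-\tau_0$.

By \eqref{shear}, the field $F^\circ+a$ has the covectors
\[
\xi^++\frac a{1+c},\qquad\zeta+\frac{ca}{1+c}.
\]
At time $t_q$ both point within an angle $o(1)$ of $e_2$. A covector of slope at most $1$ at $t_q$ is therefore a combination of them with coefficients of opposite signs. We conclude that
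\begin{equation}\label{cone}
\text{slope at most $1$ at $t_q$ implies slope at most $2k$ at $t^*$.}
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:game}]
At each level of generation $q$, play the wave over the actual field that agrees at $t^*$ with the ideal wave constructed above.

On $I_q$, all fields before the last move are $O(L^{0.27})$ in the rescaled variables. By Gr\"onwall's inequality, one move multiplies the discrepancy between the actual and ideal fields by at most $\exp(L^{0.3})$. Since $N_qL^{0.3}\ll X$, all discrepancies are below $e^{-X/2}$. So the actual final field satisfies (A1), (A2), and \eqref{cone} with $3k$ in place of $2k$.

On $[0,t^*]$ we apply Lemma~\ref{lem:history} inductively. Each wave is at most $3L^{-50}E_{q-1}$ on $[t_{q-1},t^*]$ and at most $e^{-X}$ earlier. Hence its hypothesis holds again at the next move.

We can now sum the lengths. On $I_q$, the first $N_q-1$ waves are covered by the term $L^{1/3}A_{q-1}1_{I_q}$ of $\Gamma_{q-1}$. The last wave is covered by \eqref{last} and \eqref{early}. The contributions on $[t_{q-1},t^*]$ fit in the unused part of $(1+L_{q-1}^{-\delta})E_{q-1}$. Everything else, summed over all generations, is less than $1$. This proves the first bound in \eqref{gamebounds}.

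Generation $q$ increases $\int|B|$ by at most $L^{1-\delta/2}$. The same quantity bounds $\int_0^{t^*}(\Gamma_q-\Gamma_{q-1})$ and $\int_{t^*}^{t_q}\Gamma_q$. Since $Y_q-Y_{q-1}\ge L^{1-3\varepsilon/2}$, we obtain the second bound. Condition (A3) then follows from \eqref{cone} and Lemma~\ref{lem:history}. Finally, that lemma and \eqref{Gam} give
\[
|a_j(0)|\le|a_j(t^*)|\exp\int_0^{t^*}(|B_{j-1}|-\kappa)\le e^{CY-\Lambda_{q-1}}. \qedhere
\]
\end{proof}

\section{Selection of one new layer}\label{sec:layer}

\subsection{The tree of seeds}\label{ss:tree}
Define $y_q\ge1$ by
\begin{equation}\label{yq}
\psi(y_q)-\tfrac32y_q=\Lambda_q .
\end{equation}
Since $s>2$ and $b\le1+\nu/4$, we have $L^{1-\nu}\le y_q-y_{q-1}\le2L$. For $q\ge1$ let
\[
\log R=\frac{y_q-y_{q-1}}{(M+12)N_q},
\]
and give generation $0$ the same $R$ as generation $1$. Then \eqref{R} holds. Since $y_{q+1}\le4y_{q-1}$ and $\nu$ is small, the values of $\log R$ in consecutive generations differ by less than one percent.

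Write $R_j$ for the ratio of the generation containing level $j$. Define
\[
\lambda_j=R_j^{M+12}\lambda_{j-1},\qquad\ell_j=R_j/\lambda_j,\qquad d_j=R_j^M\ell_j ,
\]
normalized so that $\lambda_j=e^{y_q}$ at the last level of each generation $q$. These are the frequency, the envelope size, and the cutoff length.

Each level of generation $0$ has a single \emph{node}, at the origin. Its label $(\alpha,\omega)$ is $(0,e_2)$, except at the last level, where it is $(L_0,e_2)$. At a level $j$ of generation $q\ge1$, let $\alpha$ run through the multiples of $e^{-5X-\Lambda_{q-1}}$ in $[0,e^{X-\Lambda_{q-1}}]$, and let $\omega$ run through an $e^{-5X}$-net of the circle. There are at most $e^{12X}\le R_j$ labels. Give each node of level $j-1$ one child for each label. Place the children in a row with spacing $R_j^4d_j$, within distance $R_j^5d_j$ of the parent. Set
\[
\Theta_n(x)=\sum_j\ \sum_{z\text{ of level }j}\frac{\alpha_z}{\lambda_j}\,\chi\Big(\frac{x-z}{\ell_j}\Big)\sin\big(\lambda_j\omega_z\cdot(x-z)\big).
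\]
This function has compact support. Since $(q+1)N_qX\ll L$, there are at most $e^{L/100}$ nodes in the generations up to $q$.

To measure a perturbation near the tree, put $\epsilon_m=4^{-m}(m+2)^{-2}$. Let $r_{j,-1}=d_j$, and $r_{j,m}=2^{-m}\ell_{j+1}$ for $m\ge0$. With $q$ the generation of $j$, define
\[
\mathcal Q(h)=\sum_j\ \sum_{z\text{ of level }j}\ \sum_{m\ge-1}\left(\frac{\|(1-P_{r_{j,m}})h\|_{L^2(B(z,R_j^4d_j))}}{\epsilon_m\,\ell_{j+1}^2R_{j+1}^{-1}e^{-\Lambda_q}}\right)^2 .
\]

\begin{lemma}\label{lem:tree}
We have $\|\Theta_n\|_{s,b}\le e^{CL_0}$. There is a finite $C_n$ such that
\[
\int_{\R^2}\mathcal Q(h(\cdot+x))\,dx\le C_n\|h\|_{s,b}^2,\qquad\mathcal Q(h)\le C_n\|\nabla h\|_{s,b}^2 .
\]
\end{lemma}

\begin{proof}
In generation $q\ge1$, each of the lengths $r=\lambda_j^{-1},\ell_j,\ell_{j+1},d_j,R_j^4d_j$ satisfies
\[
r=e^{-y_q+O(L)},\qquad\psi(\log(1/r))=\psi(y_q)+O(L).
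\]
By the decay of $\widehat\chi$ and \eqref{yq}, the seeds of this generation have total norm at most
\[
\exp\big(-\Lambda_q-2y_q+\psi(y_q)+CL\big)=\exp(-y_q/2+CL).
\]
For $q\le n$ we have $L\le CL_0$, and for $q\ge n$ we have $y_q\ge L^{1+\varepsilon/8}$. Thus the sum over $q$ is at most $e^{CL_0}$. The one seed of generation $0$ obeys the same bound.

With $D=R_j^4d_j$, the integral over translations of a squared numerator in $\mathcal Q$ equals
\[
\pi D^2\|(1-P_{r_{j,m}})h\|_{L^2}^2 .
\]
By convexity of $\psi$, the last norm is at most $2^{-ms}e^{-\psi(y_q)+CL}\|h\|_{s,b}$. Since $s>2$, the sum in $m$ converges. So generation $q\geq1$ contributes at most $\|h\|_{s,b}^2$ times the square of
\[
\exp\big(y_q-\psi(y_q)+\Lambda_q+CL\big)=\exp(-y_q/2+CL).
\]
This is summable, and generation $0$ has finitely many nodes. For the last estimate, use $\|(1-P_r)h\|_{L^2}\le D\|(1-P_r)\nabla h\|_{L^2}$ for $r\le D$.
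\end{proof}

\subsection{The inductive state}
For the rest of this section assume that
\begin{equation}\label{assume}
\|h\|_{s,b}\le\exp(L_0^{3/2}),\qquad\mathcal Q(h)\le1,\qquad T_*(\Theta_n+h)>1 .
\end{equation}
Let $\rho$ be the solution and $u$ its velocity. The only global bound we use is
\[
\|\rho\|_{L^2}+\|\rho\|_{L^\infty}+\|u\|_{L^2}\le\exp(L_0^2).
\]
Put $W_j(t)=\exp(-\int_t^1\Gamma^j)$. Unprimed scales refer to level $j$, and primed scales to level $j+1$.

\begin{definition}
A \emph{state at level $j$} consists of a node $z_j$, a play $F_0,\dots,F_j$ that follows the strategy of Proposition~\ref{prop:game}, and a pair $(\bar\rho,\bar u)$ on $[0,1]\times\R^2$. The pair has frequencies at most $2\lambda R$ and $L^2$ norms at most $\exp(L^5)$, and $\dv\bar u=0$. If $Z(t)$ is the $\bar u$-trajectory of $z_j$ and $\mathcal B=B(Z(t),d)$, we require:
\begin{enumerate}[label=(S\arabic*)]
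\item $|\nabla\bar\rho|+|\nabla\bar u|\le e^X$ on $\mathcal B$, and $|\nabla\bar u+B_j^{\mathsf T}|+|\nabla\bar\rho-G_j|\le R^{-4}$ at $Z(t)$.
\item $\|\rho-\bar\rho\|_{L^2(\mathcal B)}+\|u-\bar u\|_{L^2(\mathcal B)}\le R'^{-1/2}\ell'^2W_j(t)$.
\item $|\rho-\bar\rho|\le d'/R'$ on $\mathcal B$.
\end{enumerate}
\end{definition}

At level $0$ take $z_0=0$, $\bar\rho=0$, $\bar u=0$, and $\mathcal B=\R^2$. The empty levels of generation $0$ make $\ell_1\ge\exp(L_0^{5/2})$, so (S2) and (S3) follow from the global bound.

\begin{proposition}[One-step extension]\label{prop:step}
A state at level $j-1$ extends to a state at level $j$. Moreover, $|G_{j-1}(1)|\le C\|\nabla\rho(1)\|_{L^\infty}+1$.
\end{proposition}

\begin{proof}
Let $(\bar\rho,\bar u)$ be the pair at level $j-1$, and write $(B,G)=F_{j-1}$.

\smallskip
\emph{Step 1: choice of the child.}
Let $a_j$ be the wave prescribed by the strategy. A wave over $F_{j-1}$ with a unit initial vector is bounded by $e^{\Lambda_{q-1}+CY}$. It is Lipschitz in that vector with a constant of the same form. By \eqref{gamebounds}, some child $z_j$ of $z_{j-1}$ has a label $(\alpha,\omega)$ such that the wave starting from $\alpha\omega$ is within $e^{-3X}$ of $a_j$.

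Let $Z^\flat(t)$ be the $\bar u$-trajectory of $z_j$. By (S1) and Bernstein's inequality, $\nabla\bar u$ and $\nabla\bar\rho$ vary by at most $R^{-4}$ within distance $2e^XR^5d$ of the parent's trajectory. By Gr\"onwall's inequality, $Z^\flat$ stays within half that distance.

\smallskip
\emph{Step 2: the background.}
Set $\rho^\flat=P_d\rho$, $u^\flat=P_du$, and $T=T_d$. Then $\rho^\sharp=\rho-\rho^\flat$ satisfies exactly
\[
\partial_t\rho^\sharp+(u^\flat+T\rho^\sharp)\cdot\nabla\rho^\sharp+\nabla\rho^\flat\cdot T\rho^\sharp=f:=P_d(u\cdot\nabla\rho)-u^\flat\cdot\nabla\rho^\flat .
\]
The operator $P_d$ fixes $\bar\rho$, $\bar u$, and $\bar u\cdot\nabla\bar\rho$. With $\bar w=\rho-\bar\rho$ and $U=u-\bar u$, we thus have $\rho^\flat=\bar\rho+P_d\bar w$, $u^\flat=\bar u+P_dU$, and
\[
f=[P_d,\bar u\cdot\nabla]\bar w+[P_d,\nabla\bar\rho\,\cdot]U+\dv P_d(U\bar w)-P_dU\cdot\nabla P_d\bar w .
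\]
In units of $d$, (S2) bounds $\bar w$ and $U$ in $L^2$ by $R^{-2M}W_{j-1}$. Hence, on $B(Z^\flat,3R^3d)$,
\begin{equation}\label{near}
|\nabla u^\flat+B^{\mathsf T}|+|\nabla\rho^\flat-G|\le R^{-3}.
\end{equation}
On this ball, in units of $d$, the higher derivatives are $\tame R^{-3}$, and $\|f\|_{H^{2K^3}}\tame R^{-2M}W_{j-1}$. Estimate \eqref{near} already gives the last assertion of the proposition.

Let $\chi^\flat=\chi((x-Z^\flat)/(R^3d))$. Let $\Psi$ be the stream function of $u^\flat-u^\flat(Z^\flat)$ that vanishes at $Z^\flat$. Then
\[
v=u^\flat(Z^\flat)+\nabla^\perp(\chi^\flat\Psi),\qquad g=\chi^\flat\nabla\rho^\flat
\]
form a background of order $2K^3$ in units of $d$, with $\Gamma=\Gamma^{j-1}$ and $\beta=C(|B|+1)$.

Lemma~\ref{lem:slow} gives $\theta^\flat$ with $\mathcal E(\theta^\flat)=\chi^\flat f$. In units of $\ell$, the pair $(v+T\theta^\flat,g+\nabla\theta^\flat)$ is a background of order $K^3$. Proposition~\ref{prop:packet} gives a packet $\theta$ over it whose initial value is the seed at $z_j$. Let $\mathcal R$ be its residual, and put
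\[
\tilde\rho=\rho^\flat+\theta^\flat+\theta,\quad\tilde u=v+T(\theta^\flat+\theta),\quad\tilde g=g+\nabla(\theta^\flat+\theta),\quad w=\rho-\tilde\rho .
\]
On $B(Z^\flat,R^3d)$ we have $u=\tilde u+Tw$, $\tilde g=\nabla\tilde\rho$, and
\begin{equation}\label{weq}
(\partial_t+\tilde u\cdot\nabla)\tilde\rho=\mathcal R,\qquad\partial_tw+(\tilde u+Tw)\cdot\nabla w+\tilde g\cdot Tw=-\mathcal R .
\end{equation}
By (S3) at level $j-1$, $|w|\le d$ on this ball.

We have $R^{-K}\le\exp(-L^{1+\nu})$, $W_j\ge e^{-2L}W_{j-1}$, and $\ell/\ell'\le e^{3L}$. Therefore
\begin{equation}\label{res}
\|\mathcal R\|_{H^4}\le e^{-10L}W_j\quad\text{in units of }\ell'.
\end{equation}

\smallskip
\emph{Step 3: the new field.}
Along each background trajectory, $\gamma\nabla\sigma$ solves the wave equation with coefficients within $R^{-2}$ of $(B,G)$. So it equals $a_j$ times the initial value of the envelope, up to $O(e^{-2X})$.

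Let $\widetilde Z$ be the $\tilde u$-trajectory of $z_j$. By \eqref{lead}, it stays where the transported envelope equals $1$. Moreover, in units of $\ell$, $\frac d{dt}\sigma(\widetilde Z)=T\theta\cdot\nabla\sigma$ has size $\tame R^{-2}$. Hence $|R\sigma(\widetilde Z)|\tame R^{-1}$, and
\[
(-\nabla\tilde u^{\mathsf T},\nabla\tilde\rho)(\widetilde Z)=F_{j-1}+a_j+O(e^{-2X}).
\]
Define $B_j=-\nabla\tilde u(\widetilde Z)^{\mathsf T}$, and solve $G_j'=B_jG_j$ with $G_j(0)=\nabla\tilde\rho(0,z_j)$. The gradient of the first equation in \eqref{weq} shows that $G_j=\nabla\tilde\rho(\widetilde Z)+O(R^{-5})$. Thus $F_j$ satisfies \eqref{game}. By \eqref{lead} and \eqref{gamebounds}, on the whole plane,
\[
|\tilde g|\le\Gamma^j+1,\qquad|\nabla\tilde u|\le\tilde\beta:=C(|B_{j-1}|+|B_j|+1),\qquad\int_0^1\tilde\beta\le X .
\]

\smallskip
\emph{Step 4: the energy estimate.}
The operator $1-P_d$ is negligible on seeds of levels below $j$, and $P_d$ is negligible on the other seeds. So on $B(z_j,R^3d)$, up to a smooth negligible error,
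\begin{equation}\label{w0}
w(0)=(1-P_d)h+\text{the seeds of the proper descendants of }z_j .
\end{equation}
A child's seed has $L^2$ norm $\tame\ell'^2R'^{-1}W_j(0)$, and there are at most $\exp(24X)$ children. Deeper levels contribute less. With $\mathcal Q(h)\le1$, we see that $w(0)$ has $L^2$ norm $\tame\ell'^2R'^{-1}W_j(0)$ on this ball.

Use the weight
\[
\phi=\exp\big(-\langle(x-\widetilde Z)/\varrho\rangle^{1/4}\big),\qquad\varrho(t)=R^2d\exp\Big(-\int_0^t\tilde\beta\Big).
\]
It satisfies $(\partial_t+\tilde u\cdot\nabla)\phi\le0$. Schur's test gives $\|\phi Tw\|_{L^2}\le(1+Cd/\varrho)\|\phi w\|_{L^2}$.

Outside the ball where \eqref{weq} holds, $\phi$ is negligible, and $(\partial_t+u\cdot\nabla)w=-(\partial_t+u\cdot\nabla)\tilde\rho$ is bounded in $L^2$ by $\exp(L^C)$. Inside the ball, $|w|\le d$, so the cubic term $\int\phi w^2\,Tw\cdot\nabla\phi$ is at most $C(d/\varrho)\|\phi w\|_{L^2}^2$. Thus, up to a negligible error,
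\[
\tfrac12\tfrac d{dt}\|\phi w\|_{L^2}^2\le(\Gamma^j+2)\|\phi w\|_{L^2}^2+\|\mathcal R\|_{L^2}\|\phi w\|_{L^2}.
\]
It follows that
\begin{equation}\label{L2}
\|w\|_{L^2(B(\widetilde Z,Rd))}+\|Tw\|_{L^2(B(\widetilde Z,Rd))}\tame\ell'^2R'^{-1}W_j(t).
\end{equation}

\smallskip
\emph{Step 5: before the children mature.}
In this step and the next we use units of $\ell'$. We apply Proposition~\ref{prop:local} to \eqref{weq}, with rates $\Gamma^j+1$ and $\tilde\beta$ and with $\mu=R'^{0.9M}$. The required higher derivatives of $\tilde u$ and $\tilde g$ are at most $1$, by \eqref{lead}.

The outer front is $b_0=\varrho_0-|x-\widetilde Z|$, where
\[
\mathsf a_0=d/\ell',\qquad\varrho_0'=-\tilde\beta\varrho_0-C_0\mathsf a_0,\qquad\varrho_0(0)=R\mathsf a_0 .
\]
For large $M$ we have $\mu\le\mathsf a_0\le\mu^3$. Also $\varrho_0\ge4\mathsf a_0$ on $[0,1]$.

Suppose first that $j\ge N_0$, and define $t'$ by $W_j(t')=R'^{-2}$. A seed of level $i>j$ with amplitude label $\alpha_z$ satisfies
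\[
\|(1-P_{2^{-m}})(\text{seed})\|_{L^2}\lesssim\epsilon_m\,\alpha_zR_i\log^2(\lambda_i\ell').
\]
The descendants of $z_j$ in the generation of level $j+1$ number $\tame1$, and they have $\alpha_z\tame W_j(0)$. In each later generation, the additional factor $e^{-L}$ in $\alpha_z$ outweighs $R_i$ and the number of nodes. By \eqref{res}, \eqref{w0}, \eqref{L2}, and $\mathcal Q(h)\le1$, the hypotheses of Proposition~\ref{prop:local} hold on $[0,t']$, with the single front $b_0$ and with $\eta_0\tame R'W_j(0)$. So, for an absolute constant $C_2\ge1$,
\begin{equation}\label{laminar}
|w|\le C_2\quad\text{on }B(\widetilde Z,3\mathsf a_0)\text{ for }t\le t'.
\end{equation}

If $j<N_0$, then $\Gamma^j=1$, and we put $t'=0$. In this case \eqref{laminar} follows directly from \eqref{w0}, $\mathcal Q(h)\le1$, and Bernstein's inequality. In both cases,
\[
\int_{t'}^1\Gamma^j\le2\log R'.
\]

\smallskip
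\emph{Step 6: confinement of the children.}
Let $Z_i$ be the $\tilde u$-trajectories of the children of $z_j$. Add the fronts $b_i=|x-Z_i|-\varrho_1$, where
\[
\varrho_1'=2\tilde\beta\varrho_1+C_0\mathsf a,\quad\varrho_1(0)=2\mu,\qquad
\mathsf a=\begin{cases}C_2,&t\le t',\\10\,\Gamma^j\varrho_1,&t>t'.\end{cases}
\]
Then $\varrho_1+\mathsf a\tame\mu R'^{20C_0}$. We fix $M$ so large that this gives $\varrho_1+\mathsf a\le R'^{M-2}$. The children stay at least $e^{-X}R'^{M+4}$ apart. So the discs $\mathcal D_i=\{b_i\le\mu\}$ are disjoint, and they lie in $B(\widetilde Z,\mathsf a_0)$.

We claim that $|w|\le\mathsf a$ on these discs. By \eqref{laminar}, this holds up to and slightly beyond $t'$. As long as it holds, Proposition~\ref{prop:local} applies with all the fronts. The seeds in \eqref{w0} now lie at distance at least $\mu$ from $\Omega(0)$, so we may take $\eta_0\tame R'^{-1}W_j(0)$. This is admissible up to time $1$. Hence $|w|\le C_2$ on $B(\widetilde Z,3\mathsf a_0)$ outside the interiors of the discs.

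Now take a point of $\mathcal D_i(t)$. Follow its true particle path backward until it reaches $\partial\mathcal D_i$ or time zero. There $|w|\le C_2$. The density $\rho$ is constant along the path. By \eqref{weq} and \eqref{res}, $\tilde\rho(Z_i)$ varies by at most $1$. At both ends of the path,
\[
|\tilde\rho-\tilde\rho(Z_i)|\le2(\Gamma^j(t)+1)\varrho_1(t),
\]
because $\Gamma^j$ and $\varrho_1$ are nondecreasing. Therefore $|w|\le9\,\Gamma^j\varrho_1$ on $\mathcal D_i(t)$. This improves the assumed bound, and the claim follows by continuity. In the original units,
\begin{equation}\label{sup}
|w|\le d'/R'^2\quad\text{on }B(\widetilde Z,3d),\quad0\le t\le1 .
\end{equation}

\smallskip
\emph{Step 7: truncation.}
With $P=P_{1/(\lambda R)}$, define the new pair by
\[
\bar\rho=\rho^\flat+P(\theta^\flat+\theta),\qquad\bar u=u^\flat+PT(\theta^\flat+\theta).
\]
By the $H^{2K}$ bounds, $(1-P)(\theta^\flat+\theta)$ satisfies the same estimates as $\mathcal R$. The new trajectory is within $R^{-K/2}\ell$ of $\widetilde Z$. Now (S1) follows from Step 3, (S2) from \eqref{L2}, and (S3) from \eqref{sup}.
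\end{proof}

\section{Global iteration and prevalence}\label{sec:global}

\begin{proposition}\label{prop:blow}
Let $n$ be large. If $\|h\|_{s,b}\le\exp(L_0^{3/2})$ and $\mathcal Q(h)\le1$, then $T_*(\Theta_n+h)\le1$.
\end{proposition}

\begin{proof}
Otherwise \eqref{assume} holds, and Proposition~\ref{prop:step} gives states at all levels. By Proposition~\ref{prop:game}, $A_q\le C\|\nabla\rho(1)\|_{L^\infty}+2$ for every $q$. This is impossible, since $A_q\to\infty$ and $\rho(1)\in H^s$ with $s>2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
Take $\Theta=\Theta_n$ for one large $n$. Combine Proposition~\ref{prop:blow} with the last estimate of Lemma~\ref{lem:tree}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The data whose solution exists on $[0,t]$ with $H^s$ norm at most $m$ form a closed set, by weak compactness and uniqueness. Hence $\{T_*=\infty\}$ is a Borel set.

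For $n\ge n_0$ put $c_n=2^{-n}(1+\|\Theta_n\|_{s,b})^{-1}$. Since $L_0=n^{4/\varepsilon}$, Lemma~\ref{lem:tree} gives $c_n^{-1}\le e^{CL_0}$. Let $x_n$ be independent random points, with $x_n$ uniform in a closed disc of area $nC_nc_n^{-2}$. Define
\[
\Xi=\sum_{n\ge n_0}c_n\Theta_n(\cdot-x_n).
\]
The series converges uniformly on the compact product of the discs. So the values of $\Xi$ form a compact subset of the unit ball.

Fix $\rho_0\in H^{s,b}$, and write
\[
\rho_0+\Xi=c_n\big(\Theta_n(\cdot-x_n)+h_n\big).
\]
The function $h_n$ is independent of $x_n$, and $\|h_n\|_{s,b}\le c_n^{-1}(\|\rho_0\|_{s,b}+1)$. For large $n$ this is at most $\exp(L_0^{3/2})$. By Lemma~\ref{lem:tree} and Markov's inequality,
\[
\mathbb P\big(\mathcal Q(h_n(\cdot+x_n))>1\big)\le(\|\rho_0\|_{s,b}+1)^2/n .
\]
The equation is invariant under translations, and $T_*(cf)=T_*(f)/c$ for $c>0$. Proposition~\ref{prop:blow} therefore gives
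\[
\mathbb P\big(T_*(\rho_0+\Xi)>c_n^{-1}\big)\le(\|\rho_0\|_{s,b}+1)^2/n .
\]
Letting $n\to\infty$ proves the theorem.
\end{proof}

\appendix
\section{Local regularity next to an uncontrolled region}

Write $w_m=(1-P_{2^{-m}})w$, and recall that $\epsilon_m=4^{-m}(m+2)^{-2}$. Let $v,g$ be a background of order $3$, except that we now assume $|g|\le\Gamma\le\mu$ and impose no bound on $\beta$. Let $T=T_d$ with $d\ge1$.

Consider finitely many \emph{fronts} $b_i=\pm(|x-Z_i(t)|-\varrho_i(t))$, with $Z_i$ and $\varrho_i$ Lipschitz. Let $\Omega(t)$ be the set where all $b_i$ are positive. We assume that $\Omega$ is bounded, and that the \emph{zones} $\{0<b_i<\mu\}$ are disjoint and contained in $\Omega$.

\begin{proposition}\label{prop:local}
There are absolute constants $C_0,C_2$ such that the following holds for all large $\mu$. Let $w\in C([0,t_*];H^s)\cap C^1([0,t_*];H^{s-1})$, with $s>2$ and $t_*\le1$. Put $\eta(t)=\eta_0\exp\int_0^t\Gamma$ and $\mathcal M=\exp(\mu^{1/4})$. Assume:
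\begin{enumerate}[label=\textup{(\roman*)}]
\item $\mathcal E(w)=\mathcal R$ in $\Omega$, and $\|\mathcal E(w)\|_{H^{-1}}+\|w\|_{L^2}+\|w\|_{L^\infty}+\eta_0^{-1}\le\mathcal M$.
\item On the $i$th zone, $|w|\le\mathsf a_i(t)$ and $(\partial_t+v\cdot\nabla)b_i\le-C_0\mathsf a_i(t)$, where $1\le\mathsf a_i\le\mu^3$.
\item $\|w\|_{L^2(\Omega)}+\|Tw\|_{L^2(\Omega)}+\|\mathcal R\|_{H^3}\le\eta$, and $\|w_m(0)\|_{L^2(\Omega(0))}\le\eta_0\epsilon_m$ for $m\ge0$.
\item $\eta^\sharp(t):=C_0\eta(t)\exp\big(C_0\int_0^t(\beta+1)\big)\le1$.
\end{enumerate}
Then $|w|\le C_2$ wherever all $b_i\ge\mu$.
\end{proposition}

No quantitative bound on a derivative of $w$ outside $\Omega$ is assumed. The velocity near $\partial\Omega$ need not be bounded in terms of $\mathsf a_i$. For this reason each frequency is given its own front, slightly ahead of the fronts of all lower frequencies.

\begin{proof}
For real $r\ge-1$, let $\Omega_r$ be the set where all $b_i>\mu(1-2^{-(r+1)/4})$. We prove by induction that
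\begin{equation}\label{tail}
\|w_m(t)\|_{L^2(\Omega_m)}\le\eta_m^\sharp(t):=\epsilon_m\eta^\sharp(t).
\end{equation}
The boundaries of the sets used at step $m$ are at distance $\gtrsim\varpi:=\mu2^{-m/4}$ from each other. At scale $2^{-m}$, kernel tails therefore contribute at most
\[
\mathcal M^2(2^m\mu)^C\exp\big(-c(\mu2^{3m/4})^{1/2}\big)\ll\eta_m^\sharp ,
\]
and we omit them. The constants below do not depend on $C_0$. The case $m=0$ follows from (iii). Let $m\ge1$, and assume \eqref{tail} for smaller indices.

\smallskip
\emph{Decomposition.}
Put $U=Tw$ and $U_m=(1-P_{2^{-m}})U=T_{2^{-m}}w_m$. Write
\[
w=P_1w+\sum_{i=1}^{m-1}(w_{i-1}-w_i)+w_{m-1},
\]
and similarly for $U$. Multiply the piece of frequency $2^i$ by a smooth cutoff supported in $\Omega_{i+1/4}$ and equal to $1$ on $\Omega_{i+1/2}$. Restrict the last piece to $\Omega_{m-1/2}$. By the induction hypothesis and Bernstein's inequality, $w=w'+w''$ and $U=U'+U''$ on $\Omega_{m-1/2}$, where
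\begin{equation}\label{dec}
\begin{gathered}
\|(w'',U'')\|_{L^2}\lesssim\eta_m^\sharp,\qquad\|(w',U')\|_{W^{1,\infty}\cap H^2}\lesssim\eta^\sharp,\\
\|\nabla^2(w',U')\|_{L^\infty}+\|\nabla^3(w',U')\|_{L^2}\lesssim8^m\eta_m^\sharp .
\end{gathered}
\end{equation}
In the same way, $\|w_m\|_{L^2(\Omega_{m-1/2})}\lesssim\eta_m^\sharp$, and $|U-U_m|\lesssim1$ on that set. Our task is to recover the constant $1$ in \eqref{tail}.

\smallskip
\emph{Commutators.}
Let $P=P_{2^{-m}}$, with kernel $\mathcal K$, and let $V=v+U$. On $\Omega_{m-1/4}$,
\[
\partial_tw_m+V\cdot\nabla w_m+g\cdot U_m=(1-P)\mathcal R+[P,V\cdot\nabla]w+[P,g\,\cdot]U .
\]
We claim that the right side is $O((\beta+1)\eta_m^\sharp)$ in $L^2(\Omega_{m-1/4})$. For the first term, use (iii) and $8^{-m}\lesssim\epsilon_m$. Since $\dv V=0$,
\[
[P,V\cdot\nabla]w(x)=\int\nabla\mathcal K(x-y)\cdot(V(y)-V(x))(w(y)-w(x))\,dy .
\]
Insert the decomposition, with $V'=v+U'$. The terms containing $w''$ or $U''$ are bounded by a constant times
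\[
\|\nabla V'\|_{L^\infty}\|w''\|_{L^2}+\|\nabla w'\|_{L^\infty}\|U''\|_{L^2}+4^m\|U''\|_{L^2}\|w''\|_{L^2}.
\]
In the remaining term, Taylor expand both increments. The kernel $\nabla\mathcal K$ annihilates the terms of degrees $2$ and $3$. The remainder is at most $C8^{-m}$ times
\[
\|\nabla V'\|_{L^\infty}\|\nabla^3w'\|_{L^2}+\|\nabla^2V'\|_{L^\infty}\|\nabla^2w'\|_{L^2}+\|\nabla^3U'\|_{L^2}\|\nabla w'\|_{L^\infty}+\|\nabla^3v\|_{L^\infty}\|\nabla w'\|_{L^2}.
\]
By \eqref{dec} and (iv), all these contributions are $O((\beta+1)\eta_m^\sharp)$. Finally,
\[
[P,g\,\cdot]U(x)=\int\mathcal K(x-y)(g(y)-g(x))\cdot U(y)\,dy .
\]
The part with $U''$ is $O(\eta_m^\sharp)$. The part with $U'$ is $O(8^{-m}\|U'\|_{H^2})$, again by vanishing moments. This proves the claim.

\smallskip
\emph{Energy.}
Let $\Phi=\prod_i\phi(b_i)$, where $\phi$ is nondecreasing and is chosen so that $\Phi=1$ on $\Omega_m$ and $\Phi=0$ off $\Omega_{m-1/4}$. We can arrange that $\sqrt\Phi$ has Lipschitz constant $O(\varpi^{-1})$, and that $\zeta_i=\sqrt{\phi'(b_i)}$ has Lipschitz constant $O(\varpi^{-3/2})$. Put $\mathcal Y=\int\Phi w_m^2$.

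The $i$th zone contributes to $\mathcal Y'$ the flux
\[
\int\zeta_i^2w_m^2\,(\partial_t+V\cdot\nabla)b_i .
\]
On the support of $\zeta_i$ we have $|w_m|\lesssim\mathsf a_i$. By \eqref{comm},
\[
\int\zeta_i^2w_m^2|U_m|\lesssim\mathsf a_i\|\zeta_iw_m\|_{L^2}\big(\|\zeta_iw_m\|_{L^2}+2^{-m}\varpi^{-3/2}\|w_m\|_{L^2(\Omega_{m-1/2}\cap\{b_i<\mu\})}\big).
\]
If $C_0$ is large, (ii) absorbs the first term, as well as the contribution of $U-U_m$. We have $\mathsf a_i4^{-m}\varpi^{-3}\le1$, and the zones are disjoint. Young's inequality therefore bounds the total flux by $C(\eta_m^\sharp)^2$.

Again by \eqref{comm},
\[
\|\sqrt\Phi\,U_m\|_{L^2}\le\mathcal Y^{1/2}+C2^{-m}\varpi^{-1}\eta_m^\sharp .
\]
Using $\Gamma\le\mu$ and the preliminary bound $\mathcal Y^{1/2}\lesssim\eta_m^\sharp$, we arrive at
\[
\mathcal Y'\le2\Gamma\mathcal Y+C(\beta+1)(\eta_m^\sharp)^2,\qquad\mathcal Y(0)\le\eta_m^\sharp(0)^2 .
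\]
For $2C_0\ge C$, the function $(\eta_m^\sharp)^2$ is a supersolution. This proves \eqref{tail}.

The set where all $b_i\ge\mu$ lies in every $\Omega_r$. Summing the Bernstein bounds for the dyadic pieces gives $|w|\lesssim\sum_m2^m\epsilon_m\lesssim1$ there.
\end{proof}

\end{document}
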